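\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\RR}{\mathcal R}
\newcommand{\NN}{\mathcal N}
\newcommand{\FF}{\mathcal F}
\newcommand{\g}{\mathfrak g}
\newcommand{\ttt}{\mathfrak t}
\newcommand{\Pg}{\mathfrak P}
\newcommand{\Mb}{\overline M}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}
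\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title{Principal bundles on K3 surfaces and Jacobi forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Combining Weyl invariant Jacobi forms with a Lagrangian dimension count, we prove that the moduli space of stable principal $G$-bundles of charge $k$ on a generically polarized K3 surface is irreducible whenever it is non-empty. Here $G$ is any simple simply connected group, and the only case left out is $(G,k)=(E_8,9)$. When $G$ has rank at least two and $k$ exceeds an explicit small bound, we also prove that the normalized Donaldson--Uhlenbeck compactification is an irreducible symplectic variety.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A principal $G$-bundle on a polarized surface is called \emph{stable} if all its reductions to maximal parabolic subgroups have negative degree. Stable orthogonal and symplectic vector bundles are the first examples. A basic question is whether the moduli space of stable bundles with fixed invariants is irreducible. For vector bundles this holds on $\PP^2$ \cite{Hul}, and on every surface once $c_2$ is large \cite{GL,OG}.

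Much less is known for other groups. On $\PP^2$ the symplectic case is due to Ottaviani \cite{Ot}. Abuaf and Boralevi \cite{AB} treat orthogonal bundles of rank $c_2$ or $c_2-1$ that are trivial on the general line, and framed bundles form a connected space for every simple simply connected group \cite{BFG}. On an arbitrary surface, Lieblich \cite{Lie} handles $\mathrm{PGL}_m$ for large $c_2$. Balaji \cite{Ba} proves existence for large $c_2$ and lists irreducibility among the basic open problems.

In this work we answer the question on K3 surfaces, without assuming that $c_2$ is large. Our model is the theory of Mukai, O'Grady, Huybrechts and Yoshioka \cite{Mu,HL,Yo}, completed in \cite{KLS,PR}: moduli spaces of sheaves on a K3 surface are irreducible, and they are the main source of irreducible symplectic varieties. That theory relies on torsion-free sheaves and on equivalences of derived categories, which do not respect a $G$-structure.

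On an elliptic surface, Friedman, Morgan and Witten \cite{FMW} and Donagi \cite{Do} describe an open part of the moduli space of $G$-bundles. It is fibered over a weighted projective space by generalized Prym varieties. Two obstacles remain: there could be components that miss this open part, and the Prym varieties could be disconnected, see \cite{As}. We remove the first by showing that \emph{every} fiber over the weighted projective space is isotropic, which forces every component to dominate it. We remove the second by a height computation on the cameral curve.

Let $G$ be simple and simply connected, with dual Coxeter number $h^\vee$, and define $k_0(G)$ and $k_1(G)$ by:
$$
\begin{array}{c|ccccccccc}
G&\SL_m&\Sp_{2r}&\Spin_7&\Spin_m,\ m\ge8&G_2&F_4&E_6&E_7&E_8\\ \hline
k_0&2m&4r&7&m-1&6&8&9&10&10\\
k_1&2m+1&4r+1&9&2\lfloor m/2\rfloor+1&7&9&11&11&11
\end{array}
$$
Write $M(G,k)$ for the moduli space of stable $G$-bundles of charge $k$. Our main results are:

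\medskip
\noindent\textbf{Theorem \ref{main}.} \emph{Let $X$ be a projective K3 surface with a generic polarization, and let $(G,k)\neq(E_8,9)$. Then $M(G,k)$ is non-empty if and only if $k\ge k_0(G)$. In that case it is an irreducible normal variety of dimension $2(h^\vee k-\dim G)$.}

\medskip
\noindent\textbf{Theorem \ref{isv}.} \emph{Suppose moreover that $G$ has rank at least two and $k\ge k_1(G)$. Then the normalized Donaldson--Uhlenbeck compactification of $M(G,k)$ is an irreducible symplectic variety, and its boundary has codimension at least two.}
\medskip

Thus every simple group of rank at least two gives an infinite series of irreducible symplectic varieties. Outside type $A$ they have no symplectic resolution when $k$ is large. For $G=\SL_m$, Theorem \ref{main} follows from the work on sheaves quoted above; for the other groups we know of no earlier irreducibility result. Bounds on the charge of the kind given by $k_0$ were predicted in string theory \cite{BIK}. Other constructions of irreducible symplectic varieties from Prym varieties can be found in \cite{BCG}.

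Section 2 introduces the moduli spaces and shows that their topology does not depend on the K3 surface. In section 3 we pass to an elliptic K3 surface and prove Theorem \ref{main}, assuming a key lemma whose proof takes up section 4. Section 5 deals with the compactification. Section 6 contains the application to orthogonal bundles, some examples, and open questions.

\section{The moduli space of $G$-bundles on a K3 surface}

\subsection{Notation}
We work over $\C$. The group $G$ has rank $r$, Lie algebra $\g$, maximal torus $T$, Weyl group $W$, root system $\Phi$ and coroot lattice $Q^\vee$. The invariant form is normalized so that long roots have square $2$. An open subset is \emph{big} if its complement has codimension at least two.

Let $(X,H)$ be a polarized K3 surface, with holomorphic $2$-form $\Omega$. For a $G$-bundle $E$ and a representation $V$ we write $E(V)$ for the associated vector bundle, and $\ad E=E(\g)$. The \emph{charge} of $E$ is the integer $k$ with $c_2(E(V))=\iota_Vk$, where $\iota_V$ is the Dynkin index and $\iota_\g=2h^\vee$. We set
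$$n:=h^\vee k-\dim G.$$
Stability always means slope stability. We denote by $\MM=\MM(G,k)$ the stack of stable bundles of charge $k$, and by $M=M(G,k)$ its quasi-projective coarse space \cite{GS}.

We use the following facts, valid for any K\"ahler class \cite{RS,AnB,LT}. A bundle $E$ is semistable if and only if $\ad E$ is. It is polystable if and only if it carries an anti-self-dual connection. The complexified holonomy group $G_E$ of this connection is connected and reductive, and $H^0(E(V))=V^{G_E}$. A polystable bundle is stable if and only if $\g^{G_E}=0$, that is, $G_E$ lies in no proper parabolic subgroup. Finally, $M$ is homeomorphic to the moduli space of anti-self-dual connections with finite stabilizer.

Let $M^\circ\subset M$ be the open set where $G_E=G$, or equivalently where $\ad E$ is stable.

\subsection{Smoothness results and a bound on the charge}

\begin{lem}\label{smooth}
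The stack $\MM$ is smooth of pure dimension $2n$ and carries a symplectic form $\sigma$. The space $M$ is normal and $M^\circ$ is smooth. If $M^\circ$ is dense, then it is big.
\end{lem}

\begin{proof}
For $E$ stable, $H^0(\ad E)=H^2(\ad E)=0$, and Riemann--Roch gives $h^1(\ad E)=2n$. Serre duality and the Killing form define $\sigma$, as in \cite{Mu}. So $M$ has quotient singularities, and on $M^\circ$ the only automorphisms are central.

A stable bundle with holonomy $G'\neq G$ is induced from a $G'$-bundle. The latter has unobstructed deformations, whose tangent space is a symplectic subspace of $H^1(\ad E)$. Hence $M\setminus M^\circ$ is a countable union of immersed manifolds of even dimension.
\end{proof}

For a family $\mathcal E$ over a smooth variety $Y$, the form $\sigma$ is, up to a constant, the K\"unneth component of $\ch_2(\ad\mathcal E)$ in $H^2(X,\OO_X)\otimes H^0(Y,\Omega^2_Y)$, see \cite[Chapter 10]{HL}.

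\begin{lem}\label{bound}
If $E$ is stable, then for every representation $V$:
$$\dim V-\tfrac12\iota_Vk\ \le\ \dim V^{G_E}\ \le\ \dim V\git G,$$
and no non-zero vector of $V^{G_E}$ lies in the null cone. In particular $k\ge k_0(G)$, unless $(G,k)=(E_8,9)$.
\end{lem}

\begin{proof}
The first inequality is $\chi(E(V))\le h^0(E(V))+h^2(E(V))$. If $G_E$ fixed a non-zero vector of the null cone, it would lie in Kempf's optimal parabolic subgroup of that vector. So $V^{G_E}$ meets the null cone only in $0$, and the second inequality follows.

Now take for $(\dim V,\iota_V,\dim V\git G)$ the triples $(m,1,0)$ for $\SL_m$, $(2r,1,0)$ for $\Sp_{2r}$, $(m,2,1)$ for $\Spin_m$ and $(8,2,1)$ for $\Spin_7$. For $G_2,F_4,E_6,E_7$ take $(7,2,1)$, $(26,6,2)$, $(27,6,1)$, $(56,12,1)$. For $E_8$, the inequality $n\ge0$ gives $k\ge9$.
\end{proof}

\subsection{Deformation arguments}

\begin{defn}
A \emph{wall} is a hyperplane $\zeta^\perp$, where $\zeta\in\Pic X$ and $-h^\vee k\dim G\le\zeta^2<0$. A polarization is \emph{generic} if it lies on no wall.
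\end{defn}

The walls are locally finite in the ample cone. Let $H$ be generic and let $E$ have charge at most $k$. By \cite[\S4.C]{HL}, and \cite[\S3]{PT} for real classes, semistability of $\ad E$ depends only on the chamber of $H$. Moreover, if $\ad E$ is semistable, its subsheaves of degree zero have $c_1=0$. Hence $M$ and $M^\circ$ depend only on the chamber.

The next argument is adapted from the one used for sheaves, see \cite{PT}.

\begin{prop}\label{twistor}
The homeomorphism type of the pair $(M,M^\circ)$ is the same for all generically polarized K3 surfaces.
\end{prop}

\begin{proof}
The pair is also defined for a K\"ahler class on a non-projective K3 surface. It is described by anti-self-dual connections and their holonomy, so it does not change under rotation of the complex structure of a hyperk\"ahler metric.

Move $H$ slightly to a K\"ahler class orthogonal to no non-zero class of $\Pic X$. This does not change the pair, and the resulting twistor line contains a surface with $\Pic=0$. On such a surface all degrees vanish, so the K\"ahler class is irrelevant, and every class in the positive cone is K\"ahler. By the Torelli theorem, the pair then depends only on the period, a positive plane $P$ in the real K3 lattice. It is also the same for any two such planes that lie in a positive $3$-space.

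Let $\langle u,v\rangle$ be any positive plane. Choose $w$ orthogonal to no non-zero lattice vector, with $\langle u,v,w\rangle$ positive. Two nearby periods $\langle u',v'\rangle$ and $\langle u'',v''\rangle$ with $\Pic=0$ are linked through $\langle u',w\rangle$ and $\langle v'',w\rangle$, which also have $\Pic=0$. We conclude because the period domain is connected and the periods with $\Pic=0$ are dense.
\end{proof}

\section{Irreducibility results}

In this section and the next, $\pi:X\to C=\PP^1$ is a very general elliptic K3 surface, with section $\Sigma$ and fiber class $f$. Thus $\Pic X=\Z\Sigma\oplus\Z f$, the singular fibers are nodal, and $\Sigma$ is the only section. Let $\eta$ be the generic point of $C$. We take $H=\Sigma+tf$, with $2(t-1)>h^\vee k\dim G$.

\subsection{Consequences of the elliptic fibration}

\begin{lem}\label{suitable}
The polarization $H$ is generic. A semistable bundle of charge at most $k$ is semistable on $X_\eta$. A bundle of charge $k$ is stable if all its reductions to maximal parabolic subgroups over $X_\eta$ have negative degree.
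\end{lem}

\begin{proof}
A non-zero class orthogonal to $\Sigma+sf$ has square at most $-2(s-1)$. So all classes $\Sigma+sf$ with $s\ge t$ lie in one chamber, and we may let $s\to\infty$. The second claim follows at once. So does the third, because the $H$-degrees of the subsheaves of $\ad E$ are bounded above.
\end{proof}

Let $X^{\rm sm}$ be the smooth locus of $\pi$ and set $A:=X^{\rm sm}\otimes Q^\vee$. This group scheme over $C$ parametrizes $T$-bundles of degree zero on the fibers. A weight $\lambda$ defines a map $\lambda:A\to X^{\rm sm}$. The reflection $s_\alpha$ fixes $\xi\in A$ if and only if $\alpha(\xi)=0$. We call $\xi$, and its image in $A/W$, \emph{strongly regular} if its stabilizer in $W$ is trivial.

Let $\LL_A$ be the line bundle on $A$, trivial along the zero section, whose class on the fibers is the invariant form. It is unique because $\Sigma$ is the only section of $\pi$. Let $\RR_m$ be the sheaf on $C$ of $W$-invariant sections of $\LL_A^m$, and $\RR=\bigoplus_{m\ge0}\RR_m$. These objects are pulled back from the moduli stack of stable elliptic curves, whose Hodge bundle $\omega$ pulls back to $\OO_C(2)$. On that stack, the sections of $\RR_m\otimes\omega^w$ are the $W$-invariant weak Jacobi forms of weight $w$ and index $m$.

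We use three results on these forms.
\begin{itemize}
\item On a smooth fiber, $\RR$ is a polynomial algebra in $r+1$ variables \cite{Lo,KP}.
\item For $G\ne E_8$, the ring of weak Jacobi forms is freely generated over $\C[E_4,E_6]$ by $r+1$ forms of weights $-d_i$ and indices $g_i$ \cite[Theorem 3.6]{Wi}, see also \cite{Wa}.
\item For $E_8$, it is contained in the $\C[E_4,E_6]$-algebra freely generated by nine meromorphic forms of weights $-d_i$ and indices $g_i$, whose poles lie on $E_4=0$ \cite[Theorem 3.1]{Sa}.
\end{itemize}
The pairs $(d_i,g_i)$ are:
$$
\begin{array}{l|l}
\SL_m&(0,1),(2,1),(3,1),\dots,(m,1)\\
\Sp_{2r}&(0,1),(2,1),(4,1),\dots,(2r,1)\\
\Spin_{2r+1}&(0,1),(2,1),(4,1),(6,2),(8,2),\dots,(2r,2)\\
\Spin_{2r}&(0,1),(2,1),(4,1),(r,1),(6,2),(8,2),\dots,(2r-2,2)\\
G_2&(0,1),(2,1),(6,2)\\
F_4&(0,1),(2,1),(6,2),(8,2),(12,3)\\
E_6&(0,1),(2,1),(5,1),(6,2),(8,2),(9,2),(12,3)\\
E_7&(0,1),(2,1),(6,2),(8,2),(10,2),(12,3),(14,3),(18,4)\\
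E_8&(6j-4,j)\text{ for }2\le j\le4,\quad(6j-6,j)\text{ for }1\le j\le6
\end{array}
$$
Thus $\RR$ is locally a polynomial algebra. Let $\NN_g$ be the degree $g$ part of $\RR_+/\RR_+^2$. It equals $\bigoplus_{g_i=g}\OO_C(2d_i)$ for $G\neq E_8$, and is a subsheaf of full rank of this bundle for $E_8$. In all cases, the summands of $\NN_g^\vee(gk)$ have degree at least
$$\epsilon:=\min_i\,(g_ik-2d_i).$$
The table shows that $\epsilon\ge1$ if and only if $k\ge k_1(G)$. It also shows that $\epsilon\ge0$ for $k\ge k_0(G)$, with the exceptions
\begin{equation}\label{exceptions}
(\Spin_7,7),\qquad(\Spin_{2r},2r-1),\qquad(E_6,9),
\end{equation}
for which $\epsilon=-1$.

Let $\Pg=[(\operatorname{Spec}\RR\setminus0)/\Gm]$. It is a family of weighted projective spaces over $C$, whose orbifold locus has codimension at least two in each fiber. Over a smooth fiber its coarse space is $A/W$. Near a nodal fiber, the theta series $\vartheta$ of $Q^\vee$ is a section of $\RR_1$ with $q^0$-term $1$, and the $q^0$-terms of the invariant theta series of all levels exhaust $\C[T]^W$. So over a nodal fiber, $A/W$ is the open subset $\vartheta\ne0$.

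\subsection{The characteristic map}
Let $p:\Bun\to C$ be the stack of $G$-bundles on the fibers of $\pi$. It is smooth with irreducible fibers, and its sections are the $G$-bundles on $X$. Let $\Bun^\circ$ be the open substack of semistable bundles on smooth fibers, and of bundles with trivial pullback to the normalization on nodal fibers.

Every bundle in $\Bun^\circ$ degenerates to a point $\xi\in A$, its \emph{semisimple part}, which is unique up to $W$. Over a nodal fiber, $\Bun^\circ\to A/W$ is the adjoint quotient $[G/G]\to T/W$. Over a smooth fiber, the group $Z=\Aut(\xi)$ is reductive, with Lie algebra $\mathfrak z=\ttt\oplus\bigoplus_{\alpha(\xi)=0}\g_\alpha$. By \cite{La,FGL} and Luna's slice theorem, $\Bun^\circ\to A/W$ is \'etale locally near $\xi$ the map
\begin{equation}\label{local}
C\times[\mathfrak z/Z]\longrightarrow C\times\mathfrak z\git Z.
\end{equation}
We call a bundle $P$ on a fiber \emph{regular} if $h^0(\ad P)=r$, which is the minimal value. A bundle on $X$ is \emph{regular} if it is so on every fiber.

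\begin{prop}\label{theta}
There is a line bundle $\LL$ on $\Bun$ with $p_*\LL^m=\RR_m$. Let $\Bun^*$ be the open substack where some section of $\RR_+$ is non-zero, and $\Theta:\Bun^*\to\Pg$ the resulting map.
\begin{enumerate}
\item[(a)] A bundle of charge $k$ on $X$ pulls $\LL$ back to $\OO_C(k)$.
\item[(b)] $\Theta^{-1}(A/W)=\Bun^\circ$, and there $\Theta$ is the semisimple part.
\item[(c)] Exactly one regular bundle lies over each point of $A/W$. Over a strongly regular point it is the only bundle, and its automorphism group is $T$.
\item[(d)] At a regular $P\in\Bun^*$, the map $d\Theta:H^1(\ad P)\to T_{\Pg/C}$ is bijective.
\item[(e)] The non-regular locus has codimension at least three in $\Bun^*$.
\end{enumerate}
\end{prop}

\begin{proof}
On a smooth curve, the Picard group of the stack of $G$-bundles has a generator $\LL$ with $\LL^{2h^\vee}=(\det R\Gamma(\ad))^{-1}$. In genus one, $h^0(\LL^m)$ is the number of dominant weights of level at most $m$ \cite{LS}. Extend $\LL$ from the generic fiber to $\Bun$, so that it is trivial on the trivial bundle. The formula for $\LL^{2h^\vee}$ persists up to a line bundle from $C$. It gives (a) by Grothendieck--Riemann--Roch, and shows that $\LL$ pulls back to $\LL_A$.

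The map $A\to\Bun$ is smooth at strongly regular points. Hence $p_*\LL^m\to\RR_m$ is injective and preserves the order of vanishing along each fiber. Both sheaves have the same rank, so they are equal.

(b) The sections have no common zero on $A$. So $\Theta$ is defined on $\Bun^\circ$, and is constant along the degeneration to the semisimple part. On a smooth fiber, all sections of positive powers of $\LL$ vanish at unstable bundles, by the Hilbert--Mumford criterion \cite{He}.

On a nodal fiber, the complement of $\Bun^\circ$ is an irreducible divisor $D$. Its general member pulls back to the bundle of type $\tilde\alpha^\vee$ on $\PP^1$, where $\tilde\alpha$ is the highest root. At a $T$-bundle of this type, $T$ acts non-trivially on the fiber of $\LL$, so $\vartheta$ vanishes there. Since $\vartheta$ has no zero on $\Bun^\circ$, it vanishes on all of $D$.

(c) This follows from \eqref{local} and the theory of regular elements \cite{St}.

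(d) On the regular locus, $d\Theta$ is a map between vector bundles of rank $r$, so it suffices to check the claim in codimension one. It is clear at strongly regular points, which are dense in every fiber. The remaining points of codimension one lie on the generic fiber and have $Z$ connected of semisimple rank one. There the claim is Kostant's criterion, applied to \eqref{local}.

(e) Non-regular elements have codimension three in $\mathfrak z$ and in $G$. It remains to find one regular bundle in $D$. Let $\g=\bigoplus_{j=-2}^2\g_j$ be the grading by $\tilde\alpha^\vee$. Glue the fibers at $0$ and $\infty$ of the bundle of type $\tilde\alpha^\vee$ by a general lift $x\in N(T)$ of $s_{\tilde\alpha}$. Evaluation at $0$ and $\infty$ maps the sections of $\bigoplus\g_j\otimes\OO(j)$ onto $\g_{\ge0}\times_{\g_0}\g_{\ge0}$, with kernel of dimension $\dim\g_2=1$. Since $x$ exchanges $\g_j$ and $\g_{-j}$, the gluing condition cuts out $\g_0^x=\ttt^{s_{\tilde\alpha}}$. So $h^0(\ad)=1+(r-1)=r$.
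\end{proof}

Let $\hat B$ be the scheme of graded algebra maps $\RR\to\bigoplus_m\OO_C(mk)$, and
$$B=B(G,k):=(\hat B\setminus0)/\Gm.$$
By Proposition \ref{theta}, a bundle of charge $k$ that is semistable on $X_\eta$ defines a point of $B$. By Lemma \ref{suitable} we obtain a morphism
$$\varphi:\MM\longrightarrow B.$$
A point $a\in B$ without zeros on $C$ is a section of $\Pg\to C$, and we set $T_a:=a^*T_{\Pg/C}$. This bundle is the quotient by $\OO_C$ of a bundle filtered by the $\NN_g^\vee(gk)$. Hence its summands have degree at least $\epsilon$.

\begin{lem}\label{base}
If $\epsilon\ge-1$, then $B$ is a weighted projective space, and $\Gm$ acts freely on a big open subset of $\hat B$. At such a point $a$, if it has no zeros, the tangent space of $B$ is $H^0(T_a)$. For $1\le s\le\epsilon+1$, evaluation at $s$ distinct points of $C$ is smooth and surjective with irreducible fibers.
\end{lem}

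\begin{proof}
We build an algebra map degree by degree. The obstruction to extending it to degree $g$ lies in $H^1(\NN_g^\vee(gk))=0$, and the extensions form a torsor under $H^0(\NN_g^\vee(gk))$. So $\hat B$ is a tower of affine bundles with positive weights, and weight one occurs at least twice. At each step, evaluation at $s\le\epsilon+1$ points is a surjective affine map. The tangent space is given by the Euler sequence.
\end{proof}

The next lemma is the reason why no component can escape. Its proof is a form of Mumford's argument on zero-cycles.

\begin{lem}\label{isotropic}
Let $\mathcal E$ be a family of $G$-bundles over a smooth variety $Y$. Suppose that all its members are semistable on $X_\eta$ and define the same point $a\in B$. Then the $2$-form induced on $Y$ is zero.
\end{lem}

\begin{proof}
Let $\Psi$ be the fiberwise Fourier--Mukai autoequivalence of $X$ \cite{Br}. Suppose that $X_c$ is smooth and $a(c)\ne0$. By Proposition \ref{theta}(b), the bundle $\ad\mathcal E_y|_{X_c}$ is semistable, and its Jordan--H\"older factors depend only on $a(c)$. Only finitely many $c$ are excluded, and they do not depend on $y$. Hence $\Psi(\ad\mathcal E)$ is supported on $D\times Y$, for a fixed curve $D\subset X$.

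The form in question is the component of $\ch(\ad\mathcal E)$ in $H^2(\OO_X)\otimes H^0(\Omega_Y^2)$. As $\Psi$ acts on $H^*(X)$ by a Hodge isometry, Grothendieck--Riemann--Roch shows that the form is proportional to the same component of $\ch(\Psi(\ad\mathcal E))$. This last class is represented by cycles supported on $D\times Y$. Its pairing with $\Omega$ vanishes, because $\Omega$ pulls back to zero on the normalization of $D$.
\end{proof}

\begin{lem}\label{rank}
Let $E\in\MM$, and suppose that $a=\varphi(E)$ has no zeros and is strongly regular at $\eta$. Let $\ell$ be the length of the torsion of $R^1\pi_*\ad E$, and $\FF$ its torsion-free quotient. Then $\FF\subset T_a$, and the map $H^1(\ad E)\to H^0(T_a)$ induced by $\varphi$ has rank
$$h^0(\FF)=\chi(\FF)=n-\ell/2.$$
Moreover $\ell=0$ if and only if $E$ is regular, and then $\FF=T_a$.
\end{lem}

\begin{proof}
The map $d\Theta:R^1\pi_*\ad E\to T_a$ kills the torsion and is bijective at $\eta$. The Leray spectral sequence gives
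$$0\to H^1(\pi_*\ad E)\to H^1(\ad E)\to H^0(R^1\pi_*\ad E)\to0,$$
and $H^1(\FF)=H^2(\ad E)=0$. So the rank is $h^0(\FF)$. Relative duality gives $\pi_*\ad E=\FF^\vee\otimes K_C$, whence $2n=2h^0(\FF)+\ell$. Finally, $R^1\pi_*$ commutes with base change, so $\ell=0$ if and only if $h^1(\ad E|_{X_c})=r$ for all $c$. Now apply Proposition \ref{theta}(d).
\end{proof}

\subsection{Main Theorem}

\begin{lem}[Key lemma]\label{key}
Suppose that $\epsilon\ge0$, or that $(G,k)=(E_6,9)$. A general $a\in B$ has no zeros and is strongly regular at $\eta$. The regular bundles over $a$ are stable, and they form a non-empty connected set $F_a\subset M$. If $\epsilon\ge0$, then $F_a$ is the image of an abelian variety under a map whose fibers are the cosets of a subgroup. If $\epsilon\ge1$, then $F_a\subset M^\circ$.
\end{lem}

The proof is postponed to section 4. Granting it, we obtain:

\begin{prop}\label{fibration}
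Under the same assumptions, $M$ is irreducible and $\dim B=n$. All non-empty fibers of $\varphi$ have dimension $n$, and the general fiber is $F_a$. It is an abelian variety if $\epsilon\ge0$.
\end{prop}

\begin{proof}
Lemma \ref{rank}, applied to a bundle in $F_a$, gives $\dim B=h^0(T_a)=n$. By Lemma \ref{isotropic} the fibers of $\varphi$ are isotropic, so they have dimension at most $n$. Hence they have dimension exactly $n$, and every component of $\MM$ dominates $B$.

By generic smoothness, $d\varphi$ has rank $n$ at every point of a general fiber. By Lemma \ref{rank} all these points are regular bundles, so the fiber is $F_a$. It is connected and meets every component. As $M$ is normal, its components are disjoint, so there is only one.
\end{proof}

\begin{thm}\label{main}
Let $X$ be a projective K3 surface with a generic polarization, and let $(G,k)\neq(E_8,9)$. Then $M(G,k)$ is non-empty if and only if $k\ge k_0(G)$. In that case it is an irreducible normal variety of dimension $2(h^\vee k-\dim G)$. If $k\ge k_1(G)$, then $M^\circ$ is a big open subset.
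\end{thm}

\begin{proof}
By Lemmas \ref{smooth} and \ref{bound} and Proposition \ref{twistor}, we may assume that $k\ge k_0(G)$ and that $X$ is our elliptic surface. Proposition \ref{fibration} and Lemma \ref{key} then cover everything except the spin groups in \eqref{exceptions}.

In those cases, Lemma \ref{bound} shows that $G_E$ fixes a non-isotropic vector. For $(\Spin_{2r},2r-1)$ with $r\ge5$, it lies in the standard representation, and $E$ reduces to $G'=\Spin_{2r-1}$. For $(\Spin_7,7)$ it lies in the spin representation, and $E$ reduces to $G'=G_2$. For $(\Spin_8,7)$ we apply both steps and again reach $G'=G_2$.

The reduction is stable of charge $k$, and $k=k_1(G')$. So $M(G,k)$ is the image of the open subset of $M(G',k)$ where $H^0(E(\g))=0$. This subset contains $M^\circ(G',k)$, since $\g^{G'}=0$. Hence it is non-empty and irreducible.
\end{proof}

\section{The key lemma}

The proof of Lemma \ref{key} has four steps.
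\begin{enumerate}
\item We attach to $a$ its cameral curve, and show that the monodromy group contains the reflections in all long roots.
\item We show that regular bundles over $a$ exist, and that they form a torsor under $H^1(C,J)$ for a commutative group scheme $J$.
\item We prove that $H^1(C,J)$ is connected.
\item We check stability and compute the holonomy.
\end{enumerate}
Steps (2) and (3) follow the pattern of the Hitchin fibration \cite{DG,Ng}.

\subsection{The cameral curve}
Let $a$ be a section of $A/W\to C$ that is strongly regular at $\eta$. Let $\tilde C$ be a connected component of the normalization of $C\times_{A/W}A$, and $\xi:\tilde C\to A$ the tautological map. The cover $\tilde C\to C$ is Galois, with group $\Gamma\subset W$. Set
$$\Phi':=\{\alpha\in\Phi\;|\;\alpha(\xi)\text{ vanishes at some point of }\tilde C\}.$$

Suppose that $\epsilon\ge0$ and that $a$ is general. By Lemma \ref{base} and generic smoothness, $a$ misses any given subset of $\operatorname{Spec}\RR$ of codimension two, and is transversal to any given reduced divisor. Hence $a$ is a section of $A/W$ that misses the orbifold locus. It is strongly regular at $\eta$ and at the nodal fibers, and transversal to the branch divisor of $A\to A/W$. At each ramification point of $\tilde C$ exactly one pair of roots $\pm\alpha$ vanishes, and the inertia group is $\{1,s_\alpha\}$. We may also assume that $\lambda(\xi)\not\equiv0$ for all $\lambda$ in a given finite set of non-zero weights.

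\begin{lem}\label{monodromy}
Let $a$ be general. If $\epsilon\ge0$, then $\Phi'$ contains all long roots. If $\epsilon\ge1$, then $\Gamma=W$.
\end{lem}

\begin{proof}
Since $C$ is simply connected, $\Gamma$ is generated by inertia. So $\Phi'$ is a root system with Weyl group $\Gamma$. It spans $\ttt^*$. Otherwise $\Gamma$ would fix a conjugate $\lambda$ of a fundamental weight, and $\lambda(\xi)$ would descend to a non-zero section of $\pi$.

The line bundle $\OO_X(\Sigma+2f)$ is symmetric and trivial along $\Sigma$. By the theorem of the cube,
$$q(\lambda):=\frac1{|\Gamma|}\deg\lambda(\xi)^*\OO_X(\Sigma+2f)$$
is a $\Gamma$-invariant quadratic form on the weight lattice. For a root $\alpha$ we have $q(\alpha)\ge2$, with strict inequality if and only if $\alpha\in\Phi'$.

Let $\ttt^*=\bigoplus\ttt_j^*$ be the orthogonal decomposition given by the irreducible components of $\Phi'$. By invariance, $q(\lambda)=\sum c_j(\lambda_j,\lambda_j)$ for some constants $c_j$. A root $\alpha\in\Phi'\cap\ttt_j^*$ has $q(\alpha)>2$ and $(\alpha,\alpha)\le2$, so $c_j>1$ for all $j$. Therefore every long root $\beta$ has $q(\beta)>(\beta,\beta)=2$, and so $\beta\in\Phi'$.

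Now let $\epsilon\ge1$. Consider the triples $(a,\xi_1,\xi_2)$, where $\xi_1,\xi_2\in A$ are strongly regular, lie over distinct points of $C$, and both lie on the cameral cover of $a$. By Lemma \ref{base} these triples form an irreducible variety. So the general cameral cover is irreducible, that is, $\Gamma=W$.
\end{proof}

\begin{lem}\label{e6}
Let $(G,k)=(E_6,9)$ and let $a$ be general. Then $a$ is a section of $A/W$ that misses the orbifold locus and is strongly regular at $\eta$. The group of coinvariants $Q^\vee_\Gamma$ is zero.
\end{lem}

\begin{proof}
Two of the coordinates of weight one are arbitrary sections of $\OO_C(9)$ and $\OO_C(5)$. In general they have no common zero, so $a$ misses the orbifold locus.

The pair $(F_4,9)$ has $\epsilon=2$. A general point of $B(F_4,9)$ induces a point $a'\in B(E_6,9)$, because the inclusion $F_4\subset E_6$ has Dynkin index one. This point is a section of $A/W$. It is strongly regular at $\eta$, since no root of $E_6$ vanishes on the torus of $F_4$. Both conditions are open.

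By Lemma \ref{monodromy}, the monodromy group of $a'$ is $W(F_4)$. The monodromy along a fixed loop does not change when $a'$ is slightly deformed. So up to conjugation, $\Gamma$ contains $W(F_4)=\langle s_2,s_4,s_1s_6,s_3s_5\rangle$, in Bourbaki's numbering. Apply $s_2-1$ to $\alpha_4^\vee$, $s_4-1$ to $\alpha_2^\vee$, $s_1s_6-1$ to $\alpha_3^\vee$ and $\alpha_5^\vee$, and $s_3s_5-1$ to $\alpha_1^\vee$ and $\alpha_6^\vee$. This produces all six simple coroots.
\end{proof}

From now on $a$ is general, and the assumptions of Lemma \ref{key} are in force. In all cases $\Gamma$ fixes no non-zero vector of $\ttt$.

\subsection{Regular bundles over $a$}
For $U$ \'etale over $C$, consider the $G$-bundles on $X_U$ that are regular on every fiber and satisfy $\Theta=a$. By Proposition \ref{theta}(d) they form a stack that is smooth over $C$. Its Isom schemes are smooth as well: the obstruction to lifting an isomorphism lies in $H^1(\ad P)$, and is killed by the injective map $d\Theta$. By Proposition \ref{theta}(c), the stack and its Isom schemes surject onto the base. So the stack is a gerbe.

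Its band $J$ is a smooth commutative affine group scheme over $C$. The generic fiber $J_\eta$ is the form of $T$ defined by $\tilde C\to C$.

The field $K=\C(C)$ and its completions $K_c$ have cohomological dimension one, so tori over them have trivial $H^1$ and $H^2$. Therefore the gerbe has an object over $K$, which spreads out to an open subset of $C$. At each missing point $c$ it is isomorphic over $K_c$ to an object defined on the formal disc. Gluing gives a regular bundle on $X$ over $a$, which has charge $k$ by Proposition \ref{theta}(a). The group $H^1(C,J)$ acts simply transitively on the isomorphism classes of such bundles.

\subsection{Connectedness}
Let $\tilde c\in\tilde C$ be a strongly regular point. It identifies $J$ with $T$ near its image in $C$. So a cocharacter $\lambda\in Q^\vee$ defines a $J$-torsor $J(\lambda,\tilde c)$, by modifying the trivial torsor at that point.

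These torsors generate $H^1(C,J)$. Indeed, every $J$-torsor has a rational section, since $H^1(K,J_\eta)=0$. Weak approximation holds for tori over $K$, because the norm map from a splitting field is surjective on $K_c$-points. So we may choose the section to be regular at the finitely many points where $a$ is not strongly regular.

The torsor $J(\lambda,\tilde c)$ moves in a connected family with $\tilde c$, and $J(\gamma\lambda,\gamma\tilde c)=J(\lambda,\tilde c)$ for $\gamma\in\Gamma$. Hence the group of connected components of $H^1(C,J)$ is a quotient of $Q^\vee_\Gamma$. By Lemma \ref{e6}, this settles the case $(E_6,9)$.

Suppose now that $\epsilon\ge0$. By \eqref{local}, near a branch point $J$ is the regular centralizer of a connected group of semisimple rank one. By \cite{DG}, see also \cite[\S2.4]{Ng}, the local sections of $J$ are then the $\Gamma$-equivariant maps $\psi:\tilde C\to T$ with $\alpha(\psi)=1$ wherever $\alpha(\xi)=0$.

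The norm $\prod_{\gamma\in\Gamma}\gamma(\psi\circ\gamma^{-1})$ of any local map $\psi:\tilde C\to T$ satisfies these conditions. We obtain a homomorphism
$$\mathrm{Nm}:\Pic(\tilde C)\otimes Q^\vee\longrightarrow H^1(C,J).$$
It is surjective, since it sends $\OO(\tilde c)\otimes\lambda$ to $J(\lambda,\tilde c)$.

Let $\alpha$ be a long root. By Lemma \ref{monodromy}, $\alpha(\xi)$ vanishes at some point $\tilde c_\alpha$. Choose a coordinate $u$ there with $s_\alpha u=-u$. The $T$-bundle $\OO(\tilde c_\alpha)\otimes\alpha^\vee$ has transition function $\alpha^\vee(u)$, whose norm is
$$\alpha^\vee(u)\,\alpha^\vee(-u)^{-1}=\alpha^\vee(-1).$$
This is a section of $J$ on the whole disc, because $\alpha(\alpha^\vee(-1))=1$. So $\OO(\tilde c_\alpha)\otimes\alpha^\vee$ lies in the kernel of $\mathrm{Nm}$.

The coroots of the long roots generate $Q^\vee$. Hence $\mathrm{Nm}$ is already surjective on the abelian variety $\Pic^0(\tilde C)\otimes Q^\vee$. Twisting a fixed regular bundle by these torsors gives an algebraic family that contains every regular bundle over $a$.

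\subsection{Proof of the key lemma}
Let $E$ be a regular bundle over $a$. On the geometric generic fiber,
\begin{equation}\label{split}
\ad E=(\ttt\otimes\OO)\oplus\bigoplus_{\alpha\in\Phi}L_\alpha,
\end{equation}
where the $L_\alpha$ are non-trivial line bundles of degree zero. So $E$ is semistable there.

Suppose that $E$ has a parabolic reduction of degree zero over $X_\eta$, with Lie algebra bundle $\mathfrak p$ and nilradical $\mathfrak u$. Then $\mathfrak u$ is a subbundle of degree zero of \eqref{split}. It has no sections, because the non-zero sections of \eqref{split} are not nilpotent. Hence $\mathfrak u$ has no trivial Jordan--H\"older factor, and $\ad E/\mathfrak p=\mathfrak u^\vee$ has no sections either. So $\mathfrak p$ contains $\ttt\otimes\OO$ and corresponds to a parabolic subalgebra containing $\ttt$. As $\mathfrak p$ is defined over $K$, this subalgebra is $\Gamma$-stable. Then $\Gamma$ fixes a non-zero vector of $\ttt$, a contradiction. By Lemma \ref{suitable}, $E$ is stable.

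Finally let $\epsilon\ge1$, so that $\Gamma=W$ and the $L_\alpha$ are pairwise distinct. The Lie algebra $\g_E$ of $G_E$ is semisimple and non-zero. It defines a direct summand of \eqref{split} that is a subalgebra and is defined over $K$. This summand consists of a $W$-stable subspace of $\ttt$ and a $W$-stable set of root spaces. So it contains $\ttt$.

Restricting to $\Sigma$, we see $\ttt$ as a Cartan subalgebra of an inner $K$-form of $\g_E$. Hence $\Gamma=W$ is contained in the Weyl group of $\g_E$. Every root of $G$ is then a root of $\g_E$, so $G_E=G$. This completes the proof of Lemma \ref{key}. \qed

\section{Compactifications and irreducible symplectic varieties}

A normal projective variety is \emph{symplectic} if its smooth locus carries a symplectic form that extends to a resolution. It is \emph{irreducible symplectic} if moreover, on every quasi-\'etale cover, this form generates the algebra of reflexive differential forms. We use the decomposition theorem \cite{HP}: a projective variety with canonical singularities and trivial canonical class has a quasi-\'etale cover that is a product of an abelian variety, Calabi--Yau varieties and irreducible symplectic varieties.

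Throughout this section $r\ge2$ and $k\ge k_1(G)$, so that $\epsilon\ge1$.

\subsection{The compactification}
Let $(X,H)$ be any generically polarized K3 surface. Let $M^{\mu ss}$ be the projective Donaldson--Uhlenbeck space of sheaves with the invariants of $\ad E$ \cite[\S8.2]{HL}. Its points are pairs consisting of a polystable vector bundle and an effective zero-cycle. If a sequence of stable bundles converges in $M^{\mu ss}$, then their anti-self-dual connections converge to the same pair in Uhlenbeck's sense \cite{Li,GSTW}.

The map $M\to M^{\mu ss}$ given by $E\mapsto\ad E$ is quasi-finite, because $H^1(\ad E)$ injects into $H^1(\operatorname{End}\ad E)$. We define $\Mb$ to be the normalization of the closure of its image in the function field of $M$; compare \cite{Ba}. By Zariski's main theorem, $M$ is open in $\Mb$.

\begin{prop}\label{boundary}
The variety $\Mb$ is symplectic, and $M^\circ$ is big in $\Mb$.
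\end{prop}

\begin{proof}
A point of $\Mb\setminus M$ is a limit of points of $M^\circ$. By Uhlenbeck compactness, its image in $M^{\mu ss}$ is $(\ad E',2h^\vee Z)$. Here $Z$ is a cycle of length $l\ge0$ and $E'$ is a polystable $G$-bundle of charge $k-l$. Moreover $l>0$, or $E'$ is not stable.

Since $H$ is generic, the summands of $\ad E'$ have $c_1=0$, so $G_{E'}$ is semisimple. Let $L$ be a minimal Levi subgroup containing it, and write $[L,L]=\prod G_j$, with $G_j$ simple and simply connected. Then $E'$ is induced from a point of $Y=\prod M(G_j,k_j)$, for some charges $k_j$. There are finitely many possibilities for $Y$ and $l$. It suffices to prove, whenever $Y\neq\emptyset$ and $(L,l)\ne(G,0)$, that
\begin{equation}\label{strata}
\tfrac12\dim Y+l\le n-1.
\end{equation}

The polarization is generic for each $(G_j,k_j)$. By Proposition \ref{twistor} we may therefore check \eqref{strata} on the elliptic K3 surface. The induced $G$-bundles define a map $Y\to B(G,k-l)$. The $2$-form they induce on $Y$ is non-degenerate, so by Lemma \ref{isotropic} the image $Y'$ has dimension at least $\frac12\dim Y$.

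Multiplication by sections of $\OO_C(l)$ gives a map $Y'\times\PP^l\to B(G,k)$ with finite fibers. It is not dominant. Indeed, a general $a\in B(G,k)$ has no zeros, which excludes $l>0$, and has $\Gamma=W$, which excludes $L\ne G$. This proves \eqref{strata}. Together with Theorem \ref{main}, it shows that $M^\circ$ is big.

So $\sigma$ extends to a symplectic form on the smooth locus of $\Mb$. The universal adjoint bundle exists on $X\times M^\circ$. It extends to a coherent sheaf on the product of $X$ with a resolution of $\Mb$, and $\ch_2$ of this sheaf extends $\sigma$ to the resolution.
\end{proof}

\subsection{The elliptic case}
We return to the elliptic K3 surface of section 3, and regard $\varphi$ as a map $M^\circ\to B$.

\begin{lem}\label{codim1}
Every prime divisor of $B$ is dominated by a divisor of $M^\circ$, and $\varphi$ is smooth on a big open subset of $M^\circ$.
\end{lem}

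\begin{proof}
Suppose that a prime divisor $D\subset B$ is not dominated. The fibers of $\varphi$ have dimension $n$, so $\varphi^{-1}(D)$ has codimension at least two. A non-constant function on the affine variety $B\setminus D$ then gives a non-constant regular function on $\Mb$, which is absurd.

Let $E$ be a general point of a prime divisor $D'\subset M^\circ$, and $a=\varphi(E)$. The image of $D'$ has codimension at most one, so $d\varphi$ has corank at most one at $E$. By Lemma \ref{base}, the points of $B$ with a zero have codimension at least $r\ge2$. Those that are not strongly regular at $\eta$ also have codimension at least two, as we see by evaluating at two points. So Lemma \ref{rank} applies, and $\FF\subset T_a$ has colength at most one.

The summands of $T_a$ have degree at least $1$, hence those of $\FF$ have degree at least $0$. Therefore
$$H^2(\ad E(-f))=H^1(\FF(-1))=0.$$
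This implies that the restriction map $\MM\times C\to\Bun$ is smooth along $\{E\}\times C$.

If $E$ were not regular, the preimage of the non-regular locus would have a component dominating $D'$. This component would have codimension at most two in $\MM\times C$, against Proposition \ref{theta}(e). So $E$ is regular, and $\varphi$ is smooth at $E$ by Lemma \ref{rank}.
\end{proof}

\begin{prop}\label{ellisv}
On the elliptic K3 surface, $\Mb$ is irreducible symplectic and $\pi_1(M^\circ)$ is finite.
\end{prop}

\begin{proof}
The smooth locus of $B$ is simply connected. By Lemma \ref{codim1}, all fibers of $\varphi$ over a big open subset of $B$ contain a point where $\varphi$ is smooth. So by \cite[Lemma 1.5]{No}, the map $\pi_1(F_a)\to\pi_1(M^\circ)$ is surjective for general $a$. In particular $\pi_1(M^\circ)$ is finitely generated and abelian.

Let $\tilde M=\prod Y_i\to\Mb$ be a cover given by the decomposition theorem, and $\tilde M^\circ$ the preimage of $M^\circ$. By the surjectivity above, the general fiber of $\tilde\varphi:\tilde M^\circ\to B$ is connected. It is also complete.

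Let $\OO_B(m)$ be very ample, with pullback $\mathcal H$. A section of $\mathcal H$ is constant on the general fiber, so it comes from a rational section on $B$. By Lemma \ref{codim1} this has no poles. Hence $\tilde\varphi$ is the map given by the complete linear system $|\mathcal H|$.

At most one of the $Y_i$ has non-zero irregularity. So $\mathcal H$, extended to the smooth locus of $\tilde M$, is an exterior product, and $\sigma$ is a sum of symplectic forms on the factors. It follows that $\tilde\varphi$ is a product of maps $Y_i\dashrightarrow B_i$, with $B=\prod B_i$.

Since $B$ has Picard number one, all but one of the $B_i$ are points. The fibers of $\tilde\varphi$ are isotropic, so no factor can be contracted to a point. Thus there is only one factor. It is not an abelian variety, since a sufficiently divisible complete linear system on an abelian variety maps it onto an abelian variety. So $\tilde M$ is irreducible symplectic, and hence so is $\Mb$.

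Finally, $M^\circ$ is big in $\Mb$, so it has the same first Betti number as a resolution of $\Mb$, namely zero. Therefore $\pi_1(M^\circ)$ is finite.
\end{proof}

\subsection{The general case}
We need the following result on degenerations \cite[Theorem 1.1 and the remarks after it]{KLSV}. Consider a projective family over a smooth curve. Suppose that the generic fiber is birational to a variety with canonical singularities and trivial canonical class, and that a special fiber has a reduced component that is not uniruled. Then this is its only non-uniruled component. After a finite base change, the family has a projective model near that fiber whose fibers have canonical singularities, and whose special fiber is birational to the given component. Canonical singularities are rational and Du Bois, so smooth models of the component and of the generic fiber have the same $h^{2,0}$.

\begin{thm}\label{isv}
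Let $X$ be a projective K3 surface with a generic polarization. Suppose that $G$ has rank at least two and $k\ge k_1(G)$. Then $\Mb$ is an irreducible symplectic variety, and $\Mb\setminus M$ has codimension at least two.
\end{thm}

\begin{proof}
By Propositions \ref{twistor} and \ref{ellisv}, $\pi_1(M^\circ)$ is finite, of an order $N$ that does not depend on $(X,H)$. Let $\tilde M\to\Mb$ be the quasi-\'etale cover that extends the universal cover of $M^\circ$. Its smooth locus is simply connected. By Proposition \ref{boundary} and the decomposition theorem, it is a product of irreducible symplectic varieties.

The number $\beta(X,H)$ of factors equals $h^{2,0}$ of a resolution of $\tilde M$, so it depends only on the variety $M^\circ$. We must show that $\beta=1$. We know this for the elliptic surfaces of section 3.

First we show that $\beta$ is constant in a family of generically polarized K3 surfaces over a smooth connected curve $S$. The varieties $M^\circ$ form a family $\mathbf M\to S$, which is smooth because $H^2(\ad E)=0$. Fix $0\in S$. After a finite base change, the universal cover of the geometric generic fiber is defined over the generic fiber. After a further base change, by Abhyankar's lemma and purity of the branch locus, it extends to an \'etale cover of $\mathbf M$ of degree $N$ over a neighborhood of $0$.

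Each component of the special fiber of this cover is birational to a symplectic variety, so it is not uniruled. Apply the result above to a projective completion. The special fiber is then connected, so it is the universal cover of $\mathbf M_0$. It also has the same $h^{2,0}$ as the generic fiber. This proves the claim.

We may assume that $H$ is primitive. The generically polarized K3 surfaces of degree $2d$ form a Zariski open subset of an irreducible moduli space. Any two of them lie in a family over a smooth connected curve, so $\beta$ depends only on $d$. For large $d$, the elliptic surface with $H=\Sigma+(d+1)f$ shows that $\beta=1$.

For arbitrary $d$, choose $(X,H)$ generically polarized of degree $2d$ and of Picard number at least two. The chamber of $H$ contains primitive classes of arbitrarily large degree, and they define the same $M^\circ$. So again $\beta=1$.
\end{proof}

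\section{Concluding remarks}

\subsection{Orthogonal bundles}
On a K3 surface, an orthogonal bundle with $w_2=0$ lifts to a spin bundle. These bundles are the counterpart of the orthogonal bundles with trivial general splitting studied in \cite{AB}. Stability of the underlying vector bundle is an open condition on $M(\Spin_m,k)$, and it holds on $M^\circ$. Theorem \ref{main} therefore gives:

\begin{cor}
Let $m\ge5$. On a generically polarized K3 surface, the moduli space of stable orthogonal vector bundles of rank $m$ with $w_2=0$ and given $c_2$ is either empty or irreducible of dimension $(m-2)c_2-m(m-1)$. It is empty if $c_2$ is odd, and non-empty if $c_2=2k$ with $k\ge k_1(\Spin_m)$.
\end{cor}

In the same way, the moduli space of stable symplectic vector bundles of given rank and $c_2$ is irreducible whenever it is non-empty.

\subsection{Explicit examples}
On the elliptic K3 surface, the base $B$ of the Lagrangian fibration $\varphi$ has the $g_i$ as weights, with multiplicities. For $k\ge k_1(G)$ it is singular unless $G$ has type $A$ or $C$. For instance, $G_2$ with $k=7$ gives an irreducible symplectic variety of dimension $28$, with $B=\PP(1^{12},2^3)$. The series for $E_8$ has dimensions $60k-496$, for $k\ge11$.

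\begin{prop}
If $G$ is not of type $A$ and $k$ is large, then $\Mb$ has no symplectic resolution.
\end{prop}

\begin{proof}
By the theorem of Borel and de Siebenthal, $G$ has a semisimple subgroup $G'$ of maximal rank with $Z(G')/Z(G)$ of prime order $p$. One of its simple factors $G_j$ contains a long root, and so has Dynkin index one. Hence for large $k$, Theorem \ref{main} provides a bundle $E$ of charge $k$ with $G_E=G'$, induced from general bundles for the groups $G_j$.

Near $E$ the variety $\Mb$ is $H^1(\ad E)/\mu_p$, and the fixed subspace is $H^1(E(\g'))$. The dual Coxeter numbers of the $G_j$ are smaller than $h^\vee$, so this subspace has codimension at least four for large $k$. Thus $E$ is a singular point of $\Mb$ that is terminal and locally $\mathbb Q$-factorial. Such a point has no crepant resolution.
\end{proof}

\subsection{Further questions}
Our method does not cover $(G,k)=(E_8,9)$, where $\epsilon=-6$ and Lemma \ref{base} does not apply. It also leaves open the bundles for non-simply connected groups that do not lift to the universal cover. Among these are the orthogonal bundles with $w_2\neq0$, which correspond to the case of odd $c_2$ raised in \cite{AB}. Finally, it would be interesting to compute the second Betti number and the Beauville--Bogomolov form of $\Mb$.

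\end{document}
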